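\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[top=3cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb{Z}}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\cV{{\mathcal V}}
\def\cP{{\mathcal P}}
\def\cH{{\mathcal H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Indistinguishability for the vacant set of random interlacements]{Indistinguishability of the infinite connected components for the vacant set of random interlacements on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

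\begin{abstract}
We show that on every unimodular vertex-transitive transient graph, and at every level, the infinite connected components of the vacant set of random interlacements are indistinguishable. On nonamenable graphs we prove more: an equivariant division of the infinite components into two parts of non-negligible density has a boundary of non-negligible density. It follows that the infinite component is unique precisely when the connection probabilities are bounded away from zero. The vacant set is neither insertion nor deletion tolerant, so the theorem of Lyons and Schramm does not apply. Our proof rests on a rewiring of trajectories and on a Fourier expansion between two levels.
\end{abstract}

\maketitle

\section{Introduction}

Random interlacements are a Poisson cloud of doubly-infinite random walk paths, constructed by Sznitman \cite{Sznitman} on $\Z^d$ and by Teixeira \cite{Teixeira-RI} on any transient graph. The vertices missed by the cloud form the vacant set, a percolation process with dependence of infinite range. It has at most one infinite connected component on $\Z^d$ \cite{Teixeira-Uniqueness} and, by a theorem of Mu and Sapozhnikov \cite{MS}, on every amenable vertex-transitive transient graph. Without amenability this is false, already on regular trees. In this paper we determine what takes the place of uniqueness on general transitive graphs.

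\smallskip

Throughout, $G=(V,E)$ is a connected, locally finite, transient graph with a fixed vertex $o$, and $\Gamma$ is a closed group of automorphisms of $G$ that acts transitively on $V$. Write $\Gamma_x$ for the stabilizer of $x$. The group $\Gamma$ is \emph{unimodular} if $|\Gamma_xy|=|\Gamma_yx|$ for all $x,y\in V$. This holds for a group acting on its Cayley graph. The graph is \emph{amenable} if it has finite sets with arbitrarily small ratio of boundary to volume, and in that case $\Gamma$ is always unimodular.

\smallskip

We denote by $\iota^u$ the Poisson cloud at level $u>0$ (see Section~\ref{sec:RI}) and by $\cV^u$ its vacant set, whose law is determined by
\[
\P[K\subset\cV^u]=e^{-u\,\mathrm{cap}(K)},\qquad K\subset V\text{ finite}.
\]
Let $\cV^u_\infty$ be the union of the infinite connected components of $\cV^u$. A random set $A=A(\iota^u)\subset V$, given by a measurable function of the cloud, is \emph{equivariant} if $A(\gamma\iota^u)=\gamma A(\iota^u)$ a.s.\ for each $\gamma\in\Gamma$. For example, the union of all infinite components with a given growth rate, number of ends or random walk speed is equivariant. Our first result says that no such property can hold for one infinite component and fail for another.

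\begin{theorem}\label{thm:indist}
Let $\Gamma$ be unimodular and $u>0$. If $A$ is equivariant and is a.s.\ a union of infinite connected components of $\cV^u$, then either $A=\emptyset$ a.s.\ or $A=\cV^u_\infty$ a.s.
\end{theorem}

For amenable graphs, Theorem~\ref{thm:indist} is a consequence of \cite{MS}. For nonamenable graphs it follows from a stronger statement, in which $A$ is allowed to cut through components.

\begin{theorem}\label{thm:expansion}
Let $\Gamma$ be unimodular, $G$ nonamenable and $u>0$. For every $\varepsilon>0$ there is $\delta>0$ such that every equivariant $A\subset\cV^u_\infty$ with
\[
\P[o\in A\text{ and $o$ has a neighbor in }\cV^u\setminus A]\leq\delta
\]
satisfies $\P[o\in A]\leq\varepsilon$ or $\P[o\in\cV^u_\infty\setminus A]\leq\varepsilon$.
\end{theorem}

Lyons and Schramm \cite{LS} proved indistinguishability for insertion tolerant invariant percolation. For Bernoulli percolation, the analogue of Theorem~\ref{thm:expansion} comes from the work of Chifan and Ioana \cite{CI}, see also \cite{GL,Martineau}. Results without insertion tolerance are known for random spanning forests \cite{HN,Timar}. The closest result for a vacant set is that of \cite{MS-Boolean} on Boolean models, where each obstacle is bounded.

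The obstacles in our model are infinite. Since the occupied set has no finite components, the vacant set is neither insertion nor deletion tolerant. One may remove a whole trajectory, but this changes infinitely many vertices. In \cite{MS}, modifications are kept local by rerouting trajectories through the occupied set. This requires the occupied set to be connected, which fails on every nonamenable transitive graph at small levels \cite{TT}. The difficulty is a real one, because Theorem~\ref{thm:indist} is false for general Poisson clouds of paths. On the product of a regular tree with $\Z$, take a Poisson cloud of lines $\{t\}\times\Z$ of large intensity. Every vacant component then has the form $D\times\Z$ with $D$ finite, and $|D|$ tells the components apart.

Let us describe the proof for nonamenable $G$. Fix $v>u$. Given $\iota^v$, the cloud $\iota^u$ is obtained by independent thinning. We expand the indicator that a given infinite component of $\cV^v$ lies in $A$ as a Fourier series in the thinning variables. If this indicator is not constant, its coefficients allow the component to single out finitely many trajectories. If that can be excluded, membership in $A$ is decided by $\iota^v$ alone. The decision is then the same for all infinite components of $\cV^v$, as any two of them are joined in $\cV^u$ with positive conditional probability.

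It remains to show that an infinite component cannot single out finitely many trajectories, and that it survives a small increase of the level. A failure of either would allow us to cut the component into finite pieces along a sparse boundary. Such a component has at most two ends and is \emph{thin}, which implies that an independent random walk visits it only finitely often. The key step (Proposition~\ref{prop:contacts}) is that a thin component also touches each trajectory \emph{of the cloud itself} only finitely often. To see this, we add an independent walk and exchange its future with that of the trajectory. Removing a trajectory is therefore a local modification for exactly those components that we need to rule out.

Several ingredients are borrowed. The comparison of two levels goes back to \cite{HP,HPS}, and the Fourier argument is modelled on the theory of generalized Bernoulli shifts \cite{KT}. The use of branch points follows \cite{BK,BLPS,LS}. The Green function bound for finite pieces is a form of Schramm's lemma, see \cite{Kozma}. Invariance under rewiring is familiar from loop soups \cite{Werner}.

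\smallskip

Theorem~\ref{thm:indist} yields a criterion for uniqueness in terms of the probability $\tau_u(x,y)$ that $x$ and $y$ are connected in $\cV^u$. The criterion and its corollary are the counterparts of results in \cite{LS}.

\begin{theorem}\label{thm:lro}
Let $\Gamma$ be unimodular and $u>0$. Then $\cV^u$ has a.s.\ exactly one infinite connected component if and only if $\inf_{x,y\in V}\tau_u(x,y)>0$.
\end{theorem}

\begin{corollary}\label{cor:kazhdan}
Let $G$ be a Cayley graph of an infinite group with Kazhdan's property \textup{(T)}. There is $u_{\mathrm{un}}\in(0,\infty)$ such that $\cV^u$ has a.s.\ exactly one infinite connected component if and only if $u<u_{\mathrm{un}}$. In particular, uniqueness fails at $u_{\mathrm{un}}$.
\end{corollary}

Without unimodularity, indistinguishability fails even for Bernoulli percolation \cite{LS}, but Tang \cite{Tang} showed that it holds among heavy components. Here a set $C$ is \emph{heavy} if $\sum_{x\in C}m(x)=\infty$, where $m(x)$ is the Haar measure of $\Gamma_x$.

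\begin{theorem}\label{thm:heavy}
Let $\Gamma$ be nonunimodular. For all but countably many $u>0$, an equivariant union of heavy components of $\cV^u$ is either a.s.\ empty or a.s.\ the union of all heavy components.
\end{theorem}

We do not remove the exceptional levels in Theorem~\ref{thm:heavy}. Nor do we settle whether every nonamenable transitive graph has a level with more than one infinite vacant component. The corresponding conjecture for Bernoulli bond percolation is resolved in the recent preprint \cite{OpenAI}, whose proof uses the BK inequality, a tool that is not available for the vacant set.

\smallskip

Section~\ref{sec:RI} defines the model and establishes the general facts that we need. Theorems~\ref{thm:indist} and \ref{thm:expansion} are proved in Section~\ref{sec:main}, Theorem~\ref{thm:lro} and Corollary~\ref{cor:kazhdan} in Section~\ref{sec:lro}, and Theorem~\ref{thm:heavy} in Section~\ref{sec:heavy}.

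\section{Random interlacements}\label{sec:RI}

We refer to \cite{LyP} for random walks and mass transport, to \cite{Teixeira-RI} for the construction of the model, and to \cite{LaP} for Poisson processes.

\subsection{Random walk and mass transport}

Let $d$ be the degree of $G$ and $B(x,r)$ the ball of radius $r$ around $x$. Under $\mathsf P_x$, let $(X_n)_{n\in\Z}$ be the \emph{two-sided walk} from $x$, whose forward and backward halves are independent simple random walks. Write
\[
p(x,y)=\mathsf P_x[X_1=y],\qquad g(x,y)=\sum_{n\geq0}\mathsf P_x[X_n=y],\qquad g(x,K)=\sum_{y\in K}g(x,y).
\]
The function $g$ is symmetric, and
\begin{equation}\label{eq:harnack}
g(x,y)\leq d\,g(x,y')\qquad\text{if }y\sim y'.
\end{equation}
By Cauchy--Schwarz, $\mathsf P_o[X_n=y]\leq\mathsf P_o[X_{2\lfloor n/2\rfloor}=o]$, so $g(o,y)\to0$ as $y\to\infty$. If $G$ is nonamenable, the norm $\rho$ of $p$ on $\ell^2(V)$ is less than $1$ \cite[Chapter~6]{LyP}, and hence
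\begin{equation}\label{eq:kesten}
\sum_{x,y\in K}g(x,y)\leq\frac{|K|}{1-\rho},\qquad K\subset V\text{ finite}.
\end{equation}

The ratio $m(y)/m(x)=|\Gamma_yx|/|\Gamma_xy|$ is invariant under $\Gamma$. The \emph{mass transport principle} \cite[Section~8.2]{LyP} states that every $f:V^2\to[0,\infty]$ with $f(\gamma x,\gamma y)=f(x,y)$ for all $\gamma\in\Gamma$ satisfies
\begin{equation}\label{eq:mtp}
\sum_yf(o,y)=\sum_yf(y,o)\,\frac{m(y)}{m(o)}.
\end{equation}
If $\Gamma$ is unimodular, $m$ is constant. In that case, when mass is sent according to a rule with invariant law and each vertex sends a finite expected amount, each vertex a.s.\ receives a finite amount.

\subsection{Random interlacement point process}

A \emph{trajectory} is a nearest neighbor path $w:\Z\to V$ that visits each vertex finitely often, considered up to time shift. There is a unique sigma-finite measure $\nu$ on trajectories whose restriction to those that visit a finite set $K$ is the image of
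\[
\sum_{x\in K}\mathsf P_x[\,\cdot\,;\,X_n\notin K\text{ for all }n<0],
\]
see \cite[Theorem~2.1]{Teixeira-RI}. This restriction has total mass $\mathrm{cap}(K)<\infty$. The measure $\nu$ is non-atomic and $\Gamma$-invariant.

Take a Poisson process of pairs $(w,s)$ with intensity $\nu\otimes ds$, $s>0$, and let $\iota^u$ be the point process of the trajectories with $s\leq u$. For a collection $\iota$ of trajectories, $\cV(\iota)$ is the set of vertices that none of them visits, and $\cV^u=\cV(\iota^u)$. For $u<v$, given $\iota^v$, the trajectories of $\iota^v$ belong to $\iota^u$ independently with probability $u/v$.

Decompose the two-sided walk according to its first visit to $x$, and use that $\sum_y\mathsf P_y$ is shift invariant. This shows that integrating against $\nu$ and summing over all parametrizations with $w(0)=x$ amounts to integrating against $\mathsf P_x$. The Mecke formula \cite[Theorem~4.1]{LaP} thus takes the form
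\begin{equation}\label{eq:mecke}
\E\sum_{w\in\iota^u,\ w(0)=x}\Phi(w,\iota^u)=u\,\E\otimes\mathsf E_x\big[\Phi(X,\iota^u+\delta_X)\big],\qquad\Phi\geq0,
\end{equation}
where the sum runs over parametrized trajectories. In particular, the expected number of visits of the cloud to $x$ is $u$.

\begin{lemma}\label{lem:ac}
Every almost sure property of $\iota^u$ remains almost sure after
\begin{itemize}
\item[(a)] adding finitely many independent two-sided walks from $o$;
\item[(b)] removing all trajectories that visit a given finite set $K$.
\end{itemize}
\end{lemma}

\begin{proof}
For one walk, (a) follows by taking $\Phi(w,\iota)$ in \eqref{eq:mecke} to be the indicator that the property fails for $\iota$. The general case follows by iteration. The process in (b) has the law of $\iota^u$ conditioned on $K\subset\cV^u$, an event of positive probability.
\end{proof}

\subsection{Ergodicity and spectral gap}

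\begin{lemma}\label{lem:ergodic}
If $Z(\gamma\iota^u)=Z(\iota^u)$ a.s.\ for each $\gamma\in\Gamma$, then $Z(\iota^u)$ is a.s.\ constant.
\end{lemma}

\begin{proof}
Any event can be approximated by one that depends only on the trajectories visiting a finite set $K$. By \eqref{eq:mecke}, the expected number of trajectories visiting both $K$ and $\gamma K$ is at most $2u\sum_{x\in K}g(x,\gamma K)$, which tends to $0$ as $\gamma o\to\infty$. Hence the approximating event is asymptotically independent of its translates, and invariant events are trivial.
\end{proof}

We shall twice replace a trajectory by a measure on vertices. Given a trajectory $w$ and a vertex $x$, let $w_x$ be the parametrization of $w$ in which $0$ is the first time that the distance to $x$ is minimal. Set
\[
\pi^L_{x,w}=\frac1L\sum_{k=0}^{L-1}\delta_{w_x(k)}.
\]
Write $\|\cdot\|_1$ for the $\ell^1$ norm. Since $w_x$ and $w_y$ differ by a time shift,
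\begin{equation}\label{eq:pi}
\lim_{L\to\infty}\|\pi^L_{x,w}-\pi^L_{y,w}\|_1=0\qquad\text{for all }x,y,w.
\end{equation}

\begin{lemma}\label{lem:gap}
Let $\Gamma$ be unimodular and $G$ nonamenable. Let $f_x$, $x\in V$, be bounded functions of $\iota^u$ with $f_{\gamma x}(\gamma\iota^u)=f_x(\iota^u)$ a.s.\ for each $\gamma\in\Gamma$. Then
\[
2(1-\rho)\Var(f_o)\leq\sum_yp(o,y)\,\E[(f_o-f_y)^2].
\]
\end{lemma}

\begin{proof}
Put $\nu_u=u\nu$. By the Fock space representation \cite[Theorem~18.6]{LaP},
\[
\Cov(f_x,f_y)=\sum_{k\geq1}\frac1{k!}\int T_kf_x\cdot T_kf_y\,d\nu_u^{\otimes k},
\]
where $T_kf(w_1,\dots,w_k)$ is the expectation of the iterated difference of $f$ under the addition of $w_1,\dots,w_k$. Let
\[
h_x(w)=\sum_{k\geq1}\frac1{k!}\int T_kf_x(w,\cdot)^2\,d\nu_u^{\otimes(k-1)}.
\]
Then $\int h_x\,d\nu_u=\Var(f_o)$, and $\Cov(f_x,f_y)\leq\int\sqrt{h_xh_y}\,d\nu_u$ by Cauchy--Schwarz.

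The kernel $\lambda_L(x,z)=\int h_x(w)\pi^L_{x,w}(z)\,\nu_u(dw)$ is $\Gamma$-invariant with row sums $\Var(f_o)$. By Cauchy--Schwarz and \eqref{eq:pi},
\[
\liminf_{L\to\infty}\sum_z\sqrt{\lambda_L(x,z)\lambda_L(y,z)}\geq\int\sqrt{h_xh_y}\,d\nu_u\geq\Cov(f_x,f_y).
\]
On the other hand, two applications of \eqref{eq:mtp} give
\begin{align*}
\sum_{y,z}p(o,y)\sqrt{\lambda_L(o,z)\lambda_L(y,z)}
&=\sum_{x,y}p(x,y)\sqrt{\lambda_L(x,o)\lambda_L(y,o)}\\
&\leq\rho\sum_x\lambda_L(x,o)=\rho\Var(f_o).
\end{align*}
Thus $\sum_yp(o,y)\Cov(f_o,f_y)\leq\rho\Var(f_o)$, which is equivalent to the claim.
\end{proof}

\section{Proof of Theorems~\ref{thm:indist} and \ref{thm:expansion}}\label{sec:main}

If $G$ is amenable, then $\cV^u$ has a.s.\ at most one infinite component by \cite[Theorem~1.1]{MS}, and Theorem~\ref{thm:indist} follows from Lemma~\ref{lem:ergodic}. If $G$ is nonamenable, Theorem~\ref{thm:indist} follows from Theorem~\ref{thm:expansion}, since a union of components has no vacant neighbors outside itself. It therefore suffices to prove Theorem~\ref{thm:expansion}. \emph{In the rest of this section $\Gamma$ is unimodular and $G$ is nonamenable.}

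We first show that thin components touch each trajectory finitely often (Proposition~\ref{prop:contacts}), and deduce that infinite thin components have at least three ends (Proposition~\ref{prop:ends}). This prevents infinite components from being cut into finite pieces (Proposition~\ref{prop:pieces}). The Fourier argument is in Section~\ref{sec:fourier}.

For $x\in\cV^u$, let $C_x$ be the component of $x$ in $\cV^u$, and let $C_x(r)$ be the ball of radius $r$ around $x$ in the graph metric of $C_x$.

\subsection{Thin components touch each trajectory finitely often}

\begin{definition}
A set $C\subset V$ is \emph{thin} if $g(o,C)<\infty$.
\end{definition}

By \eqref{eq:harnack} and the symmetry of $g$, thinness does not depend on $o$, and it passes from $C$ to the union of $C$ and its neighbors. So a two-sided walk a.s.\ spends only a finite time within distance $1$ of a given thin set.

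For a parametrized trajectory $w$ and a component $C$ of the vacant set, define the set of \emph{contact times}
\[
T(w,C)=\{n\in\Z\,:\,w(n)\text{ has a neighbor in }C\}.
\]

\begin{lemma}\label{lem:twosided}
Almost surely, for all $w\in\iota^u$ and all components $C$ of $\cV^u$, the set $T(w,C)$ is either finite or unbounded in both directions.
\end{lemma}

\begin{proof}
Whenever $T(w,C)$ has a largest element $t$, send unit mass from $w(n)$ to $w(t)$ for each $n\in T(w,C)$. A vertex is adjacent to at most $d$ components and is visited $u$ times in expectation, so it sends expected mass at most $du$. If $T(w,C)$ is infinite and has a largest element $t$, then $w(t)$ receives infinite mass. By \eqref{eq:mtp} this has probability zero. The same argument applies to smallest elements.
\end{proof}

\begin{proposition}\label{prop:contacts}
Almost surely, $T(w,C)$ is finite for all $w\in\iota^u$ and all thin components $C$ of $\cV^u$.
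\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lem:twosided} and transitivity, with positive probability some trajectory through $o$ has infinitely many negative contact times with a thin component. Let $X$ be a two-sided walk from $o$, independent of $\iota^u$. By \eqref{eq:mecke}, the following event has positive probability: $\cV(\iota^u+\delta_X)$ has a thin component $C$ such that $T(X,C)$ contains infinitely many negative times. We argue on this event.

Let $Y$ be another independent two-sided walk from $o$. Almost surely, $Y$ comes within distance $1$ of $C$ only finitely often. Deleting the range of $Y$ thus removes finitely many vertices from $C$ and leaves finitely many components. As $X$ visits each vertex finitely often, one of them, say $C'$, has infinitely many negative contact times with $X$. Note that $C'$ is a component of $\cV(\iota^u+\delta_X+\delta_Y)$.

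Now exchange the futures of the two walks:
\[
X'_n=\begin{cases}X_n,&n\leq0,\\Y_n,&n\geq0,\end{cases}\qquad
Y'_n=\begin{cases}Y_n,&n\leq0,\\X_n,&n\geq0.\end{cases}
\]
The triple $(\iota^u,X',Y')$ has the same law as $(\iota^u,X,Y)$, and the exchange does not alter the vacant set. So $C'$ is a component of $\cV(\iota^u+\delta_{X'}+\delta_{Y'})$. The set $T(X',C')$ is infinite, because the past of $X'$ is that of $X$. It is bounded above, because the future of $X'$ is that of $Y$. By Lemmas~\ref{lem:twosided} and \ref{lem:ac}(a), this has probability zero, a contradiction.
\end{proof}

\subsection{Infinite thin components have at least three ends}

A connected graph \emph{has at least three ends} if the removal of some finite set leaves at least three infinite components. Call $x\in\cV^u$ an \emph{$r$-branch point} if $C_x\setminus C_x(r)$ has at least three infinite components. If $C_x$ has at least three ends, then $x$ is an $r$-branch point for all large $r$.

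We recall the counting lemma behind the argument of Burton and Keane.

\begin{lemma}\label{lem:count}
Let $H$ be a connected locally finite graph, and let $B_1,\dots,B_j$, $j\geq1$, be disjoint finite connected sets such that each $H\setminus B_i$ has at least three infinite components. Then $H\setminus\bigcup_iB_i$ has at least $j+2$ infinite components.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=1$ being clear. Choose $i$ and a component $D$ of $H\setminus B_i$ so that $D$ contains as many of the other sets as possible. Then $D$ contains all of them. Indeed, if $B_k\not\subset D$ for some $k\neq i$, then $D\cup B_i$ lies in a single component of $H\setminus B_k$, contrary to maximality. So at least two infinite components of $H\setminus B_i$ contain none of the sets. Removing $B_i$ from $H\setminus\bigcup_{k\neq i}B_k$ therefore replaces one infinite component by at least two, and leaves the others intact.
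\end{proof}

\begin{proposition}\label{prop:ends}
Almost surely, every infinite thin component of $\cV^u$ has at least three ends.
\end{proposition}

\begin{proof}
We first claim that the following holds almost surely.
\begin{itemize}
\item[$(*)$] If a component $H$ contains an $r$-branch point, and $D\subset H$ is infinite with only finitely many neighbors in $H\setminus D$, then $D$ contains infinitely many $r$-branch points.
\end{itemize}
To see this, let each vertex of such an $H$ divide unit mass equally among the $r$-branch points nearest to it in the metric of $H$. The recipients of mass from $D$ either lie in $D$ or are nearest to one of the finitely many neighbors of $D$. If $(*)$ fails, there are finitely many recipients, and one of them receives infinite mass. This contradicts \eqref{eq:mtp}.

Call a component \emph{bad} if it is infinite and thin but does not have at least three ends. Suppose that $o$ lies in a bad component with probability $\beta>0$. An independent random walk is in a bad component with probability $\beta$ at each time, so with probability at least $\beta$ it is in bad components at infinitely many times. It visits each of them only finitely often. Hence there are infinitely many bad components with positive probability, and we can fix a finite connected set $K$ that meets three bad components $D_1,D_2,D_3$ with positive probability.

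On this event, remove the finitely many trajectories that visit $K$. The new vacant set has a component $H$ that contains $K\cup D_1\cup D_2\cup D_3$. Let $S_i$ be the set of neighbors of $D_i$ in $H\setminus D_i$. Every vertex of $S_i$ lies on a removed trajectory, so $S_i$ is finite by Proposition~\ref{prop:contacts}. Each $D_i$ is a component of $H\setminus(S_1\cup S_2\cup S_3)$. Thus $H$ has at least three ends, and contains an $r$-branch point for some $r$.

By Lemma~\ref{lem:ac}(b), property $(*)$ holds for the new vacant set. We can therefore find $|S_1|+1$ $r$-branch points of $H$ whose $r$-balls in $H$ are disjoint and contained in $D_1$. By Lemma~\ref{lem:count}, removing these balls from $H$ leaves at least $|S_1|+3$ infinite components. Each of them is adjacent to one of the balls, so it either meets $S_1$ or is contained in $D_1$. At least three are contained in $D_1$. Hence $D_1$ has at least three ends, a contradiction.
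\end{proof}

\subsection{Infinite components cannot be cut into finite pieces}

A \emph{system of pieces} at level $u$ is a random collection $\cP$ of disjoint finite subsets of $\cV^u$, possibly defined with additional randomness, such that the law of $(\iota^u,\cP)$ is $\Gamma$-invariant. Let $U(\cP)$ be the union of the pieces and $P_x$ the piece that contains $x\in U(\cP)$. Define
\[
\partial\cP=\{x\in U(\cP)\,:\,x\text{ has a neighbor in }\cV^u\setminus P_x\}.
\]

\begin{proposition}\label{prop:pieces}
Let $\cP_n$ be systems of pieces at level $u$. If $\P[o\in\partial\cP_n]\to0$, then $\P[o\in U(\cP_n)\cap\cV^u_\infty]\to0$.
\end{proposition}

\begin{proof}
Let $\cP$ be a system of pieces, $U=U(\cP)$ and $b=\P[o\in\partial\cP]$. Splitting each piece into its connected components changes neither $U$ nor $\partial\cP$, so we assume that the pieces are connected. For a nonnegative random function $h$ that is jointly invariant with $(\iota^u,\cP)$, spreading $h(x)$ uniformly over $P_x$ and applying \eqref{eq:mtp} gives
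\begin{equation}\label{eq:average}
\E[h(o);\,o\in U]=\E\Big[\frac1{|P_o|}\sum_{x\in P_o}h(x);\,o\in U\Big].
\end{equation}

Fix $M>0$. By Proposition~\ref{prop:ends}, there is $r$, not depending on $\cP$, such that outside an event of probability at most $1/M$,
\begin{equation}\label{eq:dichotomy}
o\in\cV^u_\infty\quad\Longrightarrow\quad g(o,C_o(r))\geq M\ \text{ or $o$ is an $r$-branch point}.
\end{equation}
We now make three estimates. First, if $o\in U$ and $C_o(r)\not\subset P_o$, then $\partial\cP$ meets $B(o,r)$. Hence
\begin{equation}\label{eq:est1}
\P[o\in U,\ C_o(r)\not\subset P_o]\leq|B(o,r)|\,b.
\end{equation}
Second, \eqref{eq:average} with $h(x)=g(x,P_x)$, together with \eqref{eq:kesten} and Markov's inequality, gives
\begin{equation}\label{eq:est2}
\P[o\in U,\ g(o,P_o)\geq M]\leq\frac1{M(1-\rho)}.
\end{equation}

Third, for a piece $P$ in a component $C$, let $P^\circ$ be the set of $r$-branch points $x\in P$ with $C_x(r)\subset P$. We can choose at least $|P^\circ|/|B(o,2r)|$ points of $P^\circ$ with disjoint balls $C_x(r)$. By Lemma~\ref{lem:count}, removing these balls from $C$ leaves at least as many infinite components. Each of these components contains a vertex outside $P$ that is adjacent to $P$, and there are at most $d\,|P\cap\partial\cP|$ such vertices in $C$. So $|P^\circ|\leq d\,|B(o,2r)|\,|P\cap\partial\cP|$, and \eqref{eq:average} gives
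\begin{equation}\label{eq:est3}
\P[o\in U,\ o\in P_o^\circ]\leq d\,|B(o,2r)|\,b.
\end{equation}

Combining \eqref{eq:dichotomy}--\eqref{eq:est3}, we obtain
\[
\P[o\in U\cap\cV^u_\infty]\leq\frac1M+\frac1{M(1-\rho)}+(d+1)|B(o,2r)|\,b.
\]
Apply this to $\cP_n$, and let $n\to\infty$ and then $M\to\infty$.
\end{proof}

We draw two consequences. The first is that infinite components survive a small increase of the level.

\begin{corollary}\label{cor:robust}
For every $u>0$, almost surely $\cV^u_\infty=\bigcup_{v>u}\cV^v_\infty$.
\end{corollary}

\begin{proof}
For $v>u$, the finite components of $\cV^v$ form a system of pieces $\cP_v$ at level $u$. If $o\in\partial\cP_v$, then $o$ has a neighbor in $\cV^u\setminus\cV^v$. Since $\P[o\in\cV^u\setminus\cV^v]\to0$ as $v\downarrow u$, Proposition~\ref{prop:pieces} applies and gives
\[
\P[o\in\cV^u_\infty\setminus\cV^v_\infty]\leq\P[o\in\cV^u\setminus\cV^v]+\P[o\in U(\cP_v)\cap\cV^u_\infty]\longrightarrow0.\qedhere
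\]
\end{proof}

The second is that an infinite component cannot single out trajectories, even approximately. By \emph{equivariant weights} at level $u$ we mean functions $\mu_x(w)\geq0$ of $\iota^u$, indexed by $x\in V$ and $w\in\iota^u$, with $\|\mu_x\|_1\leq1$ and $\mu_{\gamma x}(\gamma w;\gamma\iota^u)=\mu_x(w;\iota^u)$ a.s.\ for each $\gamma\in\Gamma$.

\begin{corollary}\label{cor:weights}
Let $\mu^n$ be equivariant weights at level $u$ such that
\[
\E\big[\|\mu^n_x-\mu^n_y\|_1;\,x,y\in\cV^u\big]\to0\qquad\text{for all }x\sim y.
\]
Then $\E\big[\|\mu^n_o\|_1;\,o\in\cV^u_\infty\big]\to0$.
\end{corollary}

\begin{proof}
Define measures on $V$ by $\lambda^n_x=\sum_w\mu^n_x(w)\pi^{L_n}_{x,w}$. Then $\|\lambda^n_x\|_1=\|\mu^n_x\|_1$ and
\[
\|\lambda^n_x-\lambda^n_y\|_1\leq\|\mu^n_x-\mu^n_y\|_1+\sum_w\mu^n_x(w)\,\|\pi^{L_n}_{x,w}-\pi^{L_n}_{y,w}\|_1.
\]
By \eqref{eq:pi} and dominated convergence, we can choose $L_n$ so large that the last sum has expectation at most $1/n$ for all $x\sim y$.

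Take an independent Poisson process on $V\times[0,1]^2$ whose intensity is counting measure times Lebesgue measure. Let each $x\in\cV^u$ pick, among the points of this process in
\[
R_x=\{(z,s,t)\,:\,s\leq\lambda^n_x(z)\},
\]
the one with the smallest $t$, if there is any. Group together the vertices that pick the same point. A vertex that picks $(z,s,t)$ can send unit mass to $z$, so the groups are finite by \eqref{eq:mtp}. They form a system of pieces $\cP_n$.

Given $\iota^u$, a vacant vertex $x$ lies in $U(\cP_n)$ with probability $1-e^{-\|\mu^n_x\|_1}\geq\frac12\|\mu^n_x\|_1$. Two vacant vertices $x,y$ act differently only if the process has a point in $R_x\triangle R_y$, which has probability at most $\|\lambda^n_x-\lambda^n_y\|_1$. Hence $\P[o\in\partial\cP_n]\to0$, and the claim follows from Proposition~\ref{prop:pieces}.
\end{proof}

\subsection{Fourier expansion between two levels}\label{sec:fourier}

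The next two facts do not use unimodularity or nonamenability, and they will serve again in Section~\ref{sec:heavy}.

Fix $v>u$ and an equivariant set $A=A(\iota^u)$, and let $F_x=\mathbf 1\{x\in A\}$. Given $\iota^v$, the variables $\xi_w=\mathbf 1\{w\in\iota^u\}$, $w\in\iota^v$, are independent with mean $q=u/v$. The products
\[
\chi_S=\prod_{w\in S}\frac{\xi_w-q}{\sqrt{q(1-q)}},\qquad S\subset\iota^v\text{ finite},
\]
form an orthonormal basis for square integrable functions of these variables. Define
\[
a_x(S)=\E[F_x\chi_S\,|\,\iota^v],\qquad\mu_x(w)=\sum_{S\ni w}\frac{a_x(S)^2}{|S|},\qquad\sigma_x^2=\Var(F_x\,|\,\iota^v).
\]
Then $\mu$ is a family of equivariant weights at level $v$. By Parseval's identity,
\[
\|\mu_x\|_1=\sum_{S\neq\emptyset}a_x(S)^2=\sigma_x^2\leq\frac14 .
\]
Cauchy--Schwarz and Parseval's identity give the first fact:
\begin{equation}\label{eq:fourier1}
\|\mu_x-\mu_y\|_1\leq\sum_{S\neq\emptyset}|a_x(S)^2-a_y(S)^2|\leq\P[F_x\neq F_y\,|\,\iota^v]^{1/2}.
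\end{equation}

For the second fact, fix a finite path from $x$ to $y$, and let $O$ be the event that it lies in $\cV^u$. Since finitely many trajectories of $\iota^v$ visit the path, $Q=\P[O\,|\,\iota^v]$ is a.s.\ positive. It does not depend on $A$. Let $\Delta=|a_x(\emptyset)-a_y(\emptyset)|$. Taking conditional expectations in
\[
\mathbf 1_O\,\Delta\leq|F_x-a_x(\emptyset)|+|F_y-a_y(\emptyset)|+\mathbf 1_O|F_x-F_y|
\]
yields $Q\Delta\leq\sigma_x+\sigma_y+\P[O,\,F_x\neq F_y\,|\,\iota^v]$. Also $\P[F_x\neq F_y\,|\,\iota^v]\leq\sigma_x+\sigma_y+\Delta$. Therefore
\begin{equation}\label{eq:fourier2}
\P[F_x\neq F_y\,|\,\iota^v]\leq\frac2Q\Big(\sigma_x+\sigma_y+\P[O,\,F_x\neq F_y\,|\,\iota^v]\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Let $A_n\subset\cV^u_\infty$ be equivariant sets for which the probability in the hypothesis tends to $0$. It suffices to show that
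\begin{equation}\label{eq:goal}
\min\big\{\P[o\in A_n],\,\P[o\in\cV^u_\infty\setminus A_n]\big\}\to0.
\end{equation}
We may assume that $\P[o\in\cV^u_\infty]>0$. Then $\cV^u_\infty\neq\emptyset$ a.s.\ by Lemma~\ref{lem:ergodic}. With $F^n_x=\mathbf 1\{x\in A_n\}$, we have
\begin{equation}\label{eq:edges}
\P[x,y\in\cV^u,\ F^n_x\neq F^n_y]\to0\qquad\text{for all }x\sim y.
\end{equation}

Fix $v>u$, and let $\mu^n$ and $\sigma^n$ be associated with $A_n$ as above. By \eqref{eq:fourier1}, Jensen's inequality and \eqref{eq:edges}, for $x\sim y$,
\[
\E\big[\|\mu^n_x-\mu^n_y\|_1;\,x,y\in\cV^v\big]\leq\P[x,y\in\cV^u,\ F^n_x\neq F^n_y]^{1/2}\to0.
\]
Corollary~\ref{cor:weights}, applied at level $v$, shows that $\sigma^n_x\to0$ in probability on the event $\{x\in\cV^v_\infty\}$.

Now let $x,y\in V$ be arbitrary. Summing \eqref{eq:edges} along the chosen path gives $\P[O,\,F^n_x\neq F^n_y]\to0$. By \eqref{eq:fourier2}, $\P[F^n_x\neq F^n_y\,|\,\iota^v]\to0$ in probability on $\{x,y\in\cV^v_\infty\}$. Hence $\P[x,y\in\cV^v_\infty,\ F^n_x\neq F^n_y]\to0$. Letting $v\downarrow u$ and using Corollary~\ref{cor:robust}, we obtain
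\begin{equation}\label{eq:agree}
\P[x,y\in\cV^u_\infty,\ F^n_x\neq F^n_y]\to0\qquad\text{for all }x,y\in V.
\end{equation}

Finally, let $f^n_x$ be the maximum of $F^n$ over the points of $\cV^u_\infty$ nearest to $x$ in $G$. For $y\sim o$ and any $R$,
\[
\P[f^n_o\neq f^n_y]\leq\P[B(o,R)\cap\cV^u_\infty=\emptyset]+\sum_{z,z'\in B(o,R+2)}\P[z,z'\in\cV^u_\infty,\ F^n_z\neq F^n_{z'}].
\]
Letting $n\to\infty$ and then $R\to\infty$, we get $\P[f^n_o\neq f^n_y]\to0$ from \eqref{eq:agree}. By Lemma~\ref{lem:gap}, $\Var(f^n_o)\to0$. As $f^n_o$ takes values in $\{0,1\}$ and equals $F^n_o$ on $\{o\in\cV^u_\infty\}$, this proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:lro} and Corollary~\ref{cor:kazhdan}}\label{sec:lro}

In this section $\Gamma$ is unimodular. Let $\cH_u$ be the Hilbert space of real functions $\zeta(x,\iota^u)$ that vanish off $\cV^u$, are constant on each component $C$ of $\cV^u$, and satisfy
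\[
\|\zeta\|^2=\E\sum_C\zeta(C)^2<\infty.
\]
The group $\Gamma$ acts on $\cH_u$ by linear isometries. Let $e_x\in\cH_u$ be the indicator of the component of $x$, taken to be zero if $x\notin\cV^u$. Then $\gamma e_x=e_{\gamma x}$ and $\langle e_x,e_y\rangle=\tau_u(x,y)$. Let $\mathcal K_u$ be the closed convex hull of $\{e_x:x\in V\}$.

\begin{lemma}\label{lem:hull}
If $0\notin\mathcal K_u$, then $\cV^u$ has a.s.\ exactly one infinite component. This is the case, in particular, if $\cH_u$ contains a nonzero $\Gamma$-invariant vector.
\end{lemma}

\begin{proof}
The unique element $\zeta\neq0$ of minimal norm in $\mathcal K_u$ is $\Gamma$-invariant. It is a limit of convex combinations of the $e_x$. Passing to a subsequence, we find deterministic probability measures $\alpha_j$ on $V$ such that, almost surely,
\begin{equation}\label{eq:density}
\zeta(C)=\lim_{j\to\infty}\alpha_j(C)\qquad\text{for all components $C$ of }\cV^u.
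\end{equation}
In particular $\sum_C\zeta(C)\leq1$. By Lemma~\ref{lem:ergodic}, $\max_C\zeta(C)$ is a.s.\ equal to a constant $a>0$.

The vector $\zeta$ vanishes on finite components. Indeed, the series
\[
\sum_{x\in V}\E\big[\zeta(x)^2/|C_x|;\,x\in\cV^u\setminus\cV^u_\infty\big]
\]
is bounded by $\|\zeta\|^2$ and all its terms are equal. So $\{x:\zeta(x)=a\}$ is a nonempty equivariant union of infinite components. By Theorem~\ref{thm:indist}, it equals $\cV^u_\infty$.

Suppose that two infinite components coexist with positive probability. Choose a finite connected set $K$ that meets two of them with positive probability, and remove the trajectories that visit $K$. By \eqref{eq:density}, with positive probability the new vacant set has a component $C$ with $\liminf_j\alpha_j(C)\geq2a$. But almost surely all components of $\cV^u$ have $\lim_j\alpha_j(C)\leq a$. This contradicts Lemma~\ref{lem:ac}(b), and the first assertion follows.

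If $\eta\neq0$ is $\Gamma$-invariant, then so is $|\eta|$, and $\langle|\eta|,e_x\rangle=\E|\eta(x)|$ is a positive number that does not depend on $x$. Hence $0\notin\mathcal K_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lro}]
If the infinite component is unique, the Harris--FKG inequality \cite[Theorem~20.4]{LaP} gives $\tau_u(x,y)\geq\P[o\in\cV^u_\infty]^2>0$. Conversely, if $\tau_u\geq c>0$, then every element of $\mathcal K_u$ has squared norm at least $c$, and Lemma~\ref{lem:hull} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kazhdan}]
Let $\Gamma$ be the group, acting on $G$ by left multiplication, let $o$ be the identity, and let $\Sigma$ be the generating set. By property (T), $G$ is nonamenable, and there is $\kappa>0$ such that any linear isometric action on a Hilbert space that has a vector $\eta$ with
\begin{equation}\label{eq:T}
\max_{s\in\Sigma}\|s\eta-\eta\|<\kappa\|\eta\|
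\end{equation}
has a nonzero invariant vector \cite{BHV}.

Let $J$ be the set of levels with a.s.\ exactly one infinite component. Since $\tau_u$ is nonincreasing in $u$, Theorem~\ref{thm:lro} shows that $u\in J$ implies $(0,u]\subset J$. The set $J$ is bounded, because on nonamenable graphs the vacant set does not percolate at large levels \cite{Teixeira-RI}. As $u\downarrow0$, we have $\|e_o\|\to1$ and $\|e_s-e_o\|^2\leq2\P[o\notin\cV^u]\to0$. So $J\neq\emptyset$ by \eqref{eq:T} and Lemma~\ref{lem:hull}.

It remains to show that $J$ has no largest element. Let $u\in J$. For $v\geq u$, let $\eta_v\in\cH_v$ be the indicator of the union of the infinite components of $\cV^v$ that meet $B(o,r)$. By uniqueness at level $u$,
\[
\|\eta_u\|^2=\P[B(o,r)\cap\cV^u_\infty\neq\emptyset],\qquad\|s\eta_u-\eta_u\|^2\leq2(1-\|\eta_u\|^2).
\]
We can thus fix $r$ so large that $\eta_u$ satisfies \eqref{eq:T}. By Corollary~\ref{cor:robust}, almost surely, for all $v$ close enough to $u$, the sets $\cV^v_\infty$ and $\cV^u_\infty$ agree on $B(o,r+1)$. Since finite vacant paths also persist, their common vertices in this ball lie in a single component of $\cV^v$ for $v$ close enough to $u$. By dominated convergence, $\eta_v$ satisfies \eqref{eq:T} for some $v>u$. By Lemma~\ref{lem:hull}, $v\in J$.
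\end{proof}

\section{Proof of Theorem~\ref{thm:heavy}}\label{sec:heavy}

Let $\Gamma$ be nonunimodular. In this case the weights $m$ take over the role of Proposition~\ref{prop:pieces}, because every trajectory has highest points.

Applying \eqref{eq:mtp} to $f=p$ gives $\mathsf E_o[m(X_1)/m(o)]=1$. The ratios $m(X_{n+1})/m(X_n)$, $n\geq0$, are i.i.d., and they are not identically $1$ because $m$ is not constant. By Jensen's inequality their logarithms have negative mean, so $m(X_n)\to0$ a.s. By \eqref{eq:mecke}, almost surely every trajectory $w$ of the cloud satisfies $m(w(n))\to0$ as $n\to\pm\infty$.

Let $\cV^u_{\mathrm h}$ be the union of the heavy components of $\cV^u$. The function $u\mapsto\P[o\in\cV^u_{\mathrm h}]$ is nonincreasing, hence right-continuous outside a countable set. Let $u$ be a point of right-continuity. Then
\begin{equation}\label{eq:heavy-robust}
\cV^u_{\mathrm h}=\bigcup_{v>u}\cV^v_{\mathrm h}\qquad\text{a.s.}
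\end{equation}

Let $A$ be an equivariant union of heavy components of $\cV^u$. Fix $v>u$, and define $F_x$, $\mu_x$ and $\sigma_x$ as in Section~\ref{sec:fourier}. Since $F$ is constant on the components of $\cV^u$, inequality \eqref{eq:fourier1} shows that $\mu_x$ is constant on the components of $\cV^v$.

If $x\in\cV^v$ and $\mu_x\neq0$, then finitely many trajectories maximize $\mu_x$. Let $Z_x$ be the set of vertices of maximal weight $m$ in the union of their ranges. This set is finite and nonempty, and it depends only on the component of $x$. Let $x$ divide unit mass equally among the points of $Z_x$. By \eqref{eq:mtp},
\[
\E\sum_{x\,:\,o\in Z_x}\frac{m(x)}{m(o)\,|Z_x|}\leq1,
\]
and the same holds with any vertex in place of $o$. So almost surely no heavy component of $\cV^v$ has $\mu_x\neq0$. That is, $\sigma_x=0$ for all $x\in\cV^v_{\mathrm h}$.

The event $O\cap\{F_x\neq F_y\}$ in \eqref{eq:fourier2} has probability zero, since $A$ is a union of components. Hence $F_x=F_y$ a.s.\ on $\{x,y\in\cV^v_{\mathrm h}\}$. Letting $v\downarrow u$ and using \eqref{eq:heavy-robust}, we see that almost surely $A$ is either empty or equal to $\cV^u_{\mathrm h}$. By Lemma~\ref{lem:ergodic}, one of the two alternatives has probability one. \qed

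\end{document}
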